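# The body of least Stokes drag: existence, non-degeneracy and partial regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among all bodies of given volume in $\mathbb R^3$ there is a compact one of least Stokes drag. No symmetry, topological constraint or perimeter penalty is imposed. Every optimal body is free of thin fluid channels, and its boundary is a $C^{1,\alpha}$ surface on a relatively open dense set. On that set the vorticity has constant length, as Pironneau predicted in 1973. In the fluid its length is strictly smaller.

## 1. Introduction

Let $\mathcal V=\{v\in L^6(\mathbb R^3;\mathbb R^3):\nabla v\in L^2,\ \operatorname{div}v=0\}$ and fix a unit vector $e$. The Stokes drag of a measurable set $E$ moving with velocity $e$ is
$$\mathcal D(E)=\inf\Big\{\int|\nabla v|^2:\ v\in\mathcal V,\ v=e\text{ a.e. on }E\Big\}.$$
Put $\mathcal D_*=\inf\{\mathcal D(E):|E|=1\}$. This is positive by Sobolev's inequality. We call $E$ *optimal* if $|E|=1$ and $\mathcal D(E)=\mathcal D_*$.

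### Previous results

Pironneau [P] derived the condition that the vorticity has constant length on a smooth optimal surface. Bourot [B] computed an axisymmetric candidate with two conical tips. Existence theorems are known in the plane under a topological constraint (Šverák [S]), and with a surface penalty (Garcke–Hecht [GH]; Bucur–Chambolle–Giacomini–Nahon [BCGN] for Navier slip). Lamboley and Nahon [LN] proved partial boundary regularity for a related planar fourth-order problem, using a two-dimensional monotonicity formula.

The best result I know for the problem above is due to De Philippis, Hirsch and Nahon [DHN]. They prove that the flow past any minimizer is Lipschitz, and state that any precise description of the boundary remains open. They also show that non-degeneracy, the usual next step in free boundary theory, fails for *local* minimizers of a class of problems containing the planar Stokes problem.

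### New results

Our existence theorem also covers the porous-medium formulation of Borrvall and Petersson [BP], as used by Garcke, Hinze, Kahle and Lam [GHKL]. The body becomes a density $\rho$, the flow is defined on a fixed domain, and the no-slip condition becomes a friction term. We show that this formulation converges without the perimeter regularization used in [GHKL].

**Theorem 1.** *Optimal sets exist. More precisely, let $\alpha_k\to\infty$, $0\le\rho_k\le1$, $\int\rho_k=1$ and $v_k\in\mathcal V$, with*
$$\limsup_k\int\big(|\nabla v_k|^2+\alpha_k\rho_k|v_k-e|^2\big)\le\mathcal D_*.$$
*After translations and along a subsequence, $\rho_k\to1_E$ in $L^1$ and $\nabla v_k\to\nabla v$ in $L^2$, where $E$ is optimal and $v$ attains $\mathcal D(E)$.*

The main result is the following.

**Theorem 2.** *Every optimal set agrees a.e. with a compact set $K$ with the following properties. Write $F=\mathbb R^3\setminus K$, $u=v-e$ and $\omega=\operatorname{curl}u$, and let $p$ be the pressure.*

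**(a)** *$K$ is the closure of its interior, $F$ is connected, and $\dim_{\mathcal H}\partial K<3$.*

**(b)** *There are $c,C,\kappa>0$ such that, for $y\in\partial K$ and $r\le1$, the set $F\cap B_r(y)$ contains a ball of radius $cr$, and*
$$\sup_{B_r(y)}|u|\ge cr,\qquad \int_{F\cap B_r(y)}e^{\kappa p}\int_{F\cap B_r(y)}e^{-\kappa p}\le Cr^6.$$

**(c)** *There are $\alpha>0$ and a relatively open **dense** set $\mathrm{Reg}\subset\partial K$ near each point of which $F$ is a $C^{1,\alpha}$ epigraph and $u\in C^{1,\alpha}(\overline F)$. It contains every point at which $K$ has a measure-theoretic normal.*

**(d)** *$|\omega|^2=\mathcal D_*/3$ on $\mathrm{Reg}$, and $|\omega|^2<\mathcal D_*/3$ in $F$.*

I do not prove that $K$ is the Pironneau–Bourot candidate, nor that $\partial K\setminus\mathrm{Reg}$ has zero area.

The proof of Theorem 2 has three main ingredients. A global pressure estimate gives non-degeneracy (§4). An excess decay argument in the style of De Giorgi gives regularity at flat points (§6). A competitor built by partial balayage produces flat points (§§7–8).

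**Tools.** We use standard estimates for the Stokes system and Nečas's inequality [G], regularity for the obstacle problem [KS], and De Giorgi's theorem on the reduced boundary. We also use Bogovskii's lemma: on a bounded John domain, every $f\in L^2$ of mean zero equals $\operatorname{div}z$ for some $z\in H^1_0$ with $\|\nabla z\|_2\le C\|f\|_2$, where $C$ depends only on the John constant [ADM]. Constants may depend on the optimal set. We pass to subsequences without comment.

## 2. Proof of Theorem 1

By scaling,
$$\int|\nabla v|^2\ge\mathcal D_*\,|\{v=e\}|^{1/3}\qquad(v\in\mathcal V).\tag{1}$$
Sequences as in the theorem exist: take $\rho_k=1_{E_k}$ for a minimizing sequence $E_k$.

Let $\rho_k'=\rho_k1_{\{|v_k|>1/2\}}$. Then $\int\rho_k'\to1$. The functions $(|v_k|-\frac14)_+$ are bounded in $H^1(\mathbb R^3)$. Sobolev's inequality on the unit lattice cubes $Q$ therefore gives $\sum_Q(\int_Q\rho_k')^{1/3}\le C$. If the cubes are ordered by decreasing mass, the $j$-th has mass at most $Cj^{-3}$.

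We may assume that, for each $i,j$, the difference of the centres of the $i$-th and $j$-th cubes either converges or tends to infinity. Choose one centre in each resulting cluster, translate it to the origin, and take weak limits $\rho^i,v^i$. The summable bound on the masses gives $\sum_i\int\rho^i=1$. Local strong convergence of the $v_k$ gives $\int\rho^i|v^i-e|^2=0$. Hence
$$\mathcal D_*\ge\sum_i\int|\nabla v^i|^2\ge\mathcal D_*\sum_i|\{v^i=e\}|^{1/3}\ge\mathcal D_*\sum_i\Big(\int\rho^i\Big)^{1/3}\ge\mathcal D_*.$$
Thus exactly one $\rho^i$ is nonzero, and it equals $1_E$ with $E=\{v^i=e\}$ optimal. The energies converge, so the gradients converge strongly. Finally, $\int|\rho_k-1_E|=2\int_E(1-\rho_k)\to0$. ∎

## 3. First estimates

Fix an optimal set with flow $v$. Put $u=v-e$ and $Z=\{u=0\}$. By (1), $Z$ agrees a.e. with the optimal set. Dilate so that $V=|Z|$ satisfies $\mathcal D_*V^{-2/3}=3$. The constant in (d) then becomes $1$.

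By (1), if $\tilde u\in u+\mathcal V$ and $|\{\tilde u=0\}|\ge V+t\ge0$, then
$$\int|\nabla\tilde u|^2-\int|\nabla u|^2\ge\mathcal D_*\big((V+t)^{1/3}-V^{1/3}\big)\ge t-Ct^2.\tag{2}$$
Set $J(w;B)=\int_B(|\nabla w|^2+1_{\{w\ne0\}})$. If $\tilde u=u$ outside a ball $B_r$, then (2) gives
$$J(u;B_r)\le J(\tilde u;B_r)+Cr^6.\tag{3}$$
If $h$ is the Stokes solution in a ball $B$ with the boundary values of $u$, then (2) gives
$$\int_B|\nabla(u-h)|^2\le C|Z\cap B|.\tag{4}$$
For every constant matrix $A$ we have
$$J(w;B)=\int_{B\cap\{w\neq0\}}\big(|\nabla w-A|^2+1-|A|^2\big)+2\int_BA:\nabla w,\tag{5}$$
and the last term depends only on the boundary values of $w$.

**The flow is Lipschitz.** This is the result of [DHN]. Here is a short version of the argument. Fix a centre. Let $M_r$ and $\beta_r$ be the mean and the root-mean-square oscillation of $\nabla u$ on $B_r$, and let $\theta_r$ be the density of $Z$ in $B_r$. By (4) and interior estimates,
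$$\beta_{sr}\le Cs\beta_r+Cs^{-3/2}\theta_r^{1/2}.$$
Fix $s$ with $Cs\le\frac14$. Then $\beta_{s^j}$ is bounded, and $|M_{sr}-M_r|\le C\beta_r$. Since $\nabla u=0$ a.e. on $Z$, we have $|M_r|^2\theta_r\le\beta_r^2$. So $\beta_{sr}\le\beta_r/2$ whenever $|M_r|$ exceeds a fixed constant. Hence $M_{s^j}$ is bounded, uniformly in $j$ and in the centre.

**The set $K$.** As $v$ is Lipschitz and in $L^6$, it tends to zero at infinity, so $Z$ is compact. Let $K\subset Z$ be the support of $1_Z\,dx$. Put
$$F=\mathbb R^3\setminus K,\qquad d=\operatorname{dist}(\cdot,K),\qquad \theta(y,r)=|K\cap B_r(y)|/|B_r|.$$
Setting $u=0$ on a bounded component of $F$ would contradict (2), so $F$ is connected. In $F$ we have $\Delta u=\nabla p$, and $p$ and $\omega$ are harmonic. Interior estimates allow the normalization $p\to0$ at infinity, and
$$|u|\le Cd,\qquad d\,|\nabla p|\le C.\tag{6}$$

**Lemma 3.** *Every ball $B\subset F$ of radius $r\le2$ satisfies $\sup_B|u|\ge cr$. There is $c_1\in(0,\frac12)$ such that, for $0<d(x)\le2$, the ball $W_x=B_{(1-c_1)d(x)}(x)$ satisfies $\int_{W_x}|\nabla u|^2\ge c\,d(x)^3$.*

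*Proof.* If $\sup_B|u|=sr$, then $|\nabla u|\le Cs$ on $\frac12B$. Cut $u$ off to zero on $\frac14B$ and correct the divergence in $\frac12B\setminus\frac14B$. This costs at most $Cs^2r^3$ and enlarges the zero set by $|\frac14B|$. So $s\ge c$ by (2).

Apply this to $B_{d(x)/2}(x)$. Since $u$ is Lipschitz and vanishes somewhere on $\partial B_{d(x)}(x)$, its oscillation on $W_x$ is at least $c\,d(x)$ if $c_1$ is small. The Lipschitz bound and Poincaré's inequality give the second claim. ∎

## 4. The pressure and non-degeneracy

**Lemma 4.** *There is $\kappa>0$ such that $e^{\kappa|p|}$ is integrable on $\{0<d\le1\}$ and the following holds. If $\eta\ge0$ is bounded, locally Lipschitz in $F$, and zero on $\{d>1\}$, then*
$$\int_F\eta\,e^{\pm\kappa p}\le C\int_Fd\,|\nabla\eta|\,e^{\pm\kappa p},\tag{7}$$
$$\int_F\eta\le C\int_Fd\,|\nabla\eta|\,(1+|p-b|)\qquad(b\in\mathbb R).\tag{8}$$

*Proof.* Let $f>0$ satisfy $|f'|\le\kappa f$ with $\kappa\le1$, and let $\Phi'=f$. Assume first that $\eta$ has compact support in $F$. Test the Stokes equation with $\eta f(p)u$. Incompressibility gives
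$$\int\eta f(p)\,u\cdot\nabla p=-\int\Phi(p)\,u\cdot\nabla\eta.$$
With (6), this yields
$$\int\eta f(p)|\nabla u|^2\le C\kappa\int\eta f(p)+C\int d\,|\nabla\eta|\,(f+|\Phi|)(p).$$
Lemma 3, the bound on $\nabla u$ and Poincaré's inequality give
$$\int_{W_x}\eta\le C\int_{W_x}\big(\eta|\nabla u|^2+d\,|\nabla\eta|\big).$$
On $W_x$, the function $f(p)$ varies by a bounded factor. Multiply by $f(p(x))\,d(x)^{-3}$ and integrate over $0<d(x)\le2$. For small $\kappa$, the two inequalities combine to
$$\int\eta f(p)\le C\int d\,|\nabla\eta|\,(f+|\Phi|)(p).\tag{9}$$

Cutting off a general $\eta$ near $K$ produces an error at most $C\int_{\{t<d<2t\}}(f+|\Phi|)(p)$. So (9) holds for all $\eta$ in the statement whenever $(f+|\Phi|)(p)$ is integrable on $\{0<d\le1\}$.

Take $f(s)=e^{\kappa\min(s,2T-s)}$ and $\Phi(s)=\int_{-\infty}^sf$, which are bounded, and take $\eta=1$ on $\{d\le\frac12\}$. Letting $T\to\infty$ shows that $e^{\kappa p}$ is integrable near $K$. The same holds for $e^{-\kappa p}$. Now (7) and (8) are cases of (9). ∎

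For $y\in K$ put
$$M_\pm(y,r)=r^{-3}\int_{F\cap B_r(y)}e^{\pm\kappa p},\qquad P=M_+M_-.$$

**Proposition 5.** *$P(y,r)$ is bounded for $y\in K$, $r>0$.*

*Proof.* By Lemma 4, $P$ is bounded for $r\ge\frac12$. It therefore suffices to prove the following for one sufficiently large $\Lambda$:

> If $r\le1$ and $P\le e^\Lambda$ at all centres and all radii $\ge r$, then $P(y,r/2)\le e^\Lambda$ for every $y\in K$.

*Step 1: reduction to the thick part of the fluid.* Let $T=B_r(y)\cap\{d\ge\delta r\}$. For a fixed small $\delta$, inequality (7) with a cutoff gives
$$M_\pm(y,r/2)\le\tfrac1{16}M_\pm(y,r)+C\sup_Te^{\pm\kappa p},$$
where $\sup_\emptyset=0$. Also $M_\pm(y,r/2)\le8M_\pm(y,r)$.

If $M_\pm(y,r/2)\le\frac18M_\pm(y,r)$ for one of the signs, then $P(y,r/2)\le P(y,r)$ and we are done. Otherwise $T\ne\emptyset$ and
$$P(y,r/2)\le Ce^{\kappa\operatorname{osc}_Tp}.$$
So it is enough to show that $\operatorname{osc}_Tp=o(\Lambda)$ as $\Lambda\to\infty$, uniformly in $y$ and $r$.

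*Step 2: removing a piece of the body.* Let $\tilde u$ minimize the Dirichlet energy among fields in $u+\mathcal V$ that vanish a.e. on $K\setminus B_{2r}(y)$. By (2) and orthogonality, $\int|\nabla(u-\tilde u)|^2\le Cr^3$. The field $\tilde u$ solves the Stokes system in $F\cup B_{2r}(y)$, with a pressure $\tilde p$ vanishing at infinity. Interior estimates give $\operatorname{osc}_{B_r(y)}\tilde p\le C$. For $g=p-\tilde p$ they give
$$\int_Fd^2|\nabla g|^2\le Cr^3,\qquad d^{5/2}|\nabla g|\le Cr^{3/2}.$$
Since $F$ is connected, integration from infinity gives $|g|\le C(r/d)^{3/2}$ on $\{d\ge\frac12\}$.

Let $x$ maximize $d\,|g|$ on $\{d\ge\delta r\}$. Put $\ell=d(x)$ and $t=|g(x)|(\ell/r)^{3/2}$. Then $\sup_T|g|\le\delta^{-3/2}t$. Fix $\epsilon\in(0,1)$. We show that $t\ge\epsilon\Lambda$ is impossible for large $\Lambda$.

Suppose that $t\ge\epsilon\Lambda$. Then $\ell<\frac12$. Translate $x$ to $0$ and rescale so that $\ell=1$; inequality (8) is scale invariant. The function $G=g/g(0)$ satisfies
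$$G(0)=1,\qquad|G|\le\tfrac12\text{ on }\{d\ge2\},\qquad\|d\nabla G\|_2+\|d^{5/2}\nabla G\|_\infty\le\frac C{\epsilon\Lambda}.$$
Put
$$\psi=\min\big((G-\tfrac12)_+,\tfrac12\big),\quad\zeta(\xi)=e^{-|\xi|/\Lambda^2},\quad w=1+|p-p(0)|,\quad I=\int_F\zeta\psi^2.$$

*Step 3: an upper bound for $I$.* By (6), $|p-p(0)|\le C$ on $B_{1/2}$. The hypothesis on $P$ holds at all rescaled radii $\ge1/\delta$. It follows that $\int_{F\cap B_R}e^{\kappa w}\le CR^6e^\Lambda$ for $R\ge1$. Hence $\int_F\zeta e^{\kappa w}\le C\Lambda^{12}e^\Lambda$, and for large $\Lambda$,
$$\int_{\{w>6\Lambda/\kappa\}}\zeta w^2\le1.$$
Apply (8) to $\eta=\zeta\psi^2$, which vanishes where $d\ge2$. Splitting the integrals at $w=6\Lambda/\kappa$, we get
$$I\le C\|d\nabla G\|_2\Big(\int\zeta\psi^2w^2\Big)^{1/2}+\frac C{\Lambda^2}\int\zeta\psi^2w\le\frac C{\epsilon\Lambda}\big(\Lambda\sqrt I+1\big)+\frac C{\Lambda^2}(\Lambda I+1).$$
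Thus $I\le C\epsilon^{-2}$ for large $\Lambda$.

*Step 4: a lower bound for $I$.* Let $k(\xi)$ be the infimum of $\int ds/d$ over paths in $F$ from $0$ to $\xi$. Then
$$d\,|\nabla k|\le1,\qquad|\log d|\le k,\qquad|\xi|\le e^k,\qquad|p-p(0)|\le Ck.$$
Fix an integer $n$. For large $\Lambda$ we have $G\ge\frac34$ and $\zeta\ge\frac12$ on $\{k\le n\}$. In particular $d<2$ there. With $V_j=|\{k\le j\}|$, we obtain $I\ge cV_n$.

For $1\le j<n$, inequality (8) with $\eta=\min(1,(j+1-k)_+)$ gives $V_j\le Cj\,(V_{j+1}-V_j)$. Since $V_1\ge|B_{1/2}|$, we get $V_n\ge cn^c$. Choosing $n$ large in terms of $\epsilon$ contradicts Step 3. ∎

**Corollary 6 (non-degeneracy).** *For $x\in\overline F$ and $r\le1$, the set $F\cap B_r(x)$ contains a ball of radius $cr$, and $\sup_{B_r(x)}|u|\ge cr$.*

*Proof.* Suppose that $0<d(x)\le\frac12$ and that $d\le2d(x)$ on $B_{Nd(x)}(x)$. Rescale so that $d(x)=1$, and put $a_j^\pm=\int_{F\cap B_j(x)}e^{\pm\kappa p}$. By (7), $a_j^\pm\le C(a_{j+1}^\pm-a_j^\pm)$ for $j<N$. Since $a_1^+a_1^-\ge|B_1|^2$, Proposition 5 gives $ce^{cN}\le a_N^+a_N^-\le CN^6$.

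So there is a fixed $N$ such that every $x$ with $0<d(x)\le\frac12$ has a point $x'\in B_{Nd(x)}(x)$ with $d(x')>2d(x)$. Start from a point of $F$ close to the given point, and iterate until $d$ first exceeds $cr$. The total displacement is at most $2Ncr$. For small $c$ this gives the ball. Lemma 3 gives the bound on $u$. ∎

In particular $\partial K$ is porous. So it has dimension less than $3$ and is a null set. As $K$ is the support of $1_K\,dx$, it is the closure of its interior. This proves (a) and (b).

## 5. Blow-ups

A *blow-up* is a locally uniform limit $U$ of $u_k=u(y_k+r_k\,\cdot)/r_k$, where $r_k\to0$ and $y_k$ tends to a point of $K$. Write $\Omega=\{U\ne0\}$, and let $F_k$ be the rescaled fluid region.

The field $U$ is Lipschitz and divergence free. It inherits the bound $\sup_{B_r(x)}|U|\ge cr$ for $x\in\overline\Omega$, so $|\partial\Omega|=0$. Compact subsets of $\Omega$ eventually lie in $F_k$. By Corollary 6, compact subsets of $\mathbb R^3\setminus\overline\Omega$ eventually avoid $\overline{F_k}$. Hence
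$$1_{F_k}\to1_\Omega,\qquad\nabla u_k\to\nabla U\qquad\text{a.e. and in }L^2_{\rm loc}.$$

Moreover, $U$ minimizes $J$ under compactly supported divergence-free perturbations. To see this, join a competitor to $u_k$ across a shell, using a cutoff and Bogovskii's lemma. Apply (3), let $k\to\infty$, and then shrink the shell.

A blow-up of a blow-up is again a blow-up, with the same convergence properties.

A *frame* is an orthonormal pair $(\tau,\nu)$. Its matrix is $A=\tau\otimes\nu$, and its *half-space solution* is $(x\cdot\nu)_+\tau$.

**Lemma 7.** *Let $U$ be a blow-up and let $B$ be a ball or $\mathbb R^3$. Let $O$ be a union of components of $\Omega\cap B$, with $|O|>0$ and $|B\setminus O|>0$. If $\operatorname{curl}U$ equals a constant $a$ on $O$, then $|a|\ge1$. If also $O=\Omega\cap B$ and $|a|=1$, then a half-space solution is a blow-up of $U$ at a point of $B$.*

*Proof.* The field $U$ is harmonic in $O$. As in Alt–Caffarelli [AC], we first show that $O$ has locally finite perimeter in $B$. For $0\le\eta\in C_c^\infty(B)$, test with $\eta1_OU/\max(|U|,t)$. The principal term on $\{|U|>t\}$ is nonnegative, so
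$$\int_{O\cap\{|U|<t\}}\eta\,|\nabla U|^2\le C_\eta t.$$
Let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. The second part of Lemma 3 holds for $U$ and $\delta$, with the same proof. Averaging over the balls $W_x$ gives $|O\cap\{\delta<t\}|=O(t)$ locally in $B$. So the functions $1_O\min(\delta/t,1)$ are locally bounded in $W^{1,1}$, and the perimeter is locally finite.

Blow up at a point of the reduced boundary of $O$. In suitable coordinates, $O$ converges to $\{x_3>0\}$. The limit $U'$ has curl $a$ there, so it is harmonic there, and it is nonzero a.e. there. It vanishes on $\{x_3=0\}$, because $1_OU$ is locally Lipschitz. Odd reflection, Liouville's theorem and incompressibility give, after a rotation, $U'=\lambda x_3e_1$ on $\{x_3>0\}$, with $\lambda=|a|>0$.

Take $0\le\zeta\in C_c^\infty(\mathbb R^3)$ and small $t>0$. On $\{x_3>0\}$, replace $U'$ by $(\partial_3\psi,0,-\partial_1\psi)$, where $\psi=\frac\lambda2(x_3-t\zeta)_+^2$. By (5), $J$ changes by
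$$t(\lambda^2-1)\int_{\{x_3=0\}}\zeta+O(t^2).$$
Hence $\lambda\ge1$. If $O=\Omega\cap B$, then $U'=0$ on $\{x_3<0\}$, which gives the last claim. ∎

## 6. Flat points are regular

For a frame, put $f=1_F|\nabla u-A|^2+1_{\{u\cdot\tau<0\}}$.

**Lemma 8.** *There are $c,s_0>0$ with the following property. If $x\in K$, $z\in F$, $s=(x-z)\cdot\nu\in(0,s_0]$ and $|x-z|\le2s$, then $\int_{B_{3s}(x)}f\ge cs^3$.*

*Proof.* Otherwise, blow up at $x$ at scale $s$. The limit satisfies $U(0)=0$, $U\cdot\tau\ge0$ and $\nabla U=1_\Omega A$ in $B_3$. So $U=h(x\cdot\nu)\tau$ there, where $h\ge0$ is nondecreasing and $h(0)=0$. Then $U$ vanishes near the limit of the points $z$, contrary to Corollary 6. ∎

For $y\in\partial K$, call a frame *admissible at $(y,r)$* if $|u(y-r\nu)|\le r/2$. Define its *excess* $\varepsilon$ by
$$\varepsilon^2=r^{-3}\int_{F\cap B_r(y)}|\nabla u-A|^2+r.$$

**Lemma 9.** *There are $s\in(0,\frac14)$ and $\varepsilon_0,C>0$ with the following property. If a frame is admissible at $(y,r)$ with excess $\varepsilon\le\varepsilon_0$, then some frame within distance $C\varepsilon$ of it is admissible at $(y,sr)$ with excess at most $\varepsilon/2$.*

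*Proof.* Consider any sequence of such data with $\varepsilon\to0$. It suffices to obtain the conclusion along a subsequence, with $s$ and $C$ independent of the sequence. We omit the index. Rescale $B_r(y)$ to $B_{20}$ and rotate so that $(\tau,\nu)=(e_1,e_3)$. Write
$$Q_t=\{|x'|<t,\ |x_3|<t\},\qquad Q_t^+=Q_t\cap\{x_3>0\}.$$

*Step 1: flatness.* In $B_{20}$ the blow-up is $h(x_3)e_1$, with $h'=1_{\{h\ne0\}}$ and $h(0)=0$. The zero set of $h$ is an interval. By admissibility it contains $[-10,0]$, and by Corollary 6 it ends at $0$. Thus $u\to(x_3)_+e_1$ in $B_{10}$. In $B_9$ we have, for some $\eta\to0$,
$$\{x_3>\eta\}\subset F\subset\{x_3>-\eta\}.$$

*Step 2: a Lipschitz hull.* On each vertical segment of $Q_4$, the component $u_1$ is nonnegative at both ends. So $\int_{Q_4\cap\{u_1<0\}}\partial_3u_1=0$, and
$$|Q_4\cap\{u_1<0\}|\le\int_{Q_4\cap\{u_1<0\}}|\partial_3u_1-1|^2.$$
Hence $\int_{Q_4}f\le C\varepsilon^2$. For $|x'|\le2$ define
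$$g(x')=\inf\{z_3+|x'-z'|:z\in F\cap Q_3\},\qquad H=Q_2\cap\{x_3>g(x')\}.$$
The function $g$ is 1-Lipschitz, $|g|\le\eta$, and $F\cap Q_2\subset H$. Lemma 8 applies at every $x\in K\cap H$, at a scale at most $2\eta$. Vitali's covering lemma gives $|K\cap H|\le C\varepsilon^2$. Therefore $\int_H|\nabla u-A|^2\le C\varepsilon^2$.

On $Q_1^+$ put
$$W(x)=\varepsilon^{-1}\big[u(x',x_3+g(x'))-(x_3+g(x')-b)e_1\big],$$
where $b\to0$ is chosen so that $W_1$ has mean zero. On $\{x_3=0\}$ we have $\varepsilon W=(b-g)e_1$. Thus $\|W\|_{H^1}\le C$, and $W\to w$ weakly in $H^1$ and strongly in $L^2$.

The limit solves the Stokes system in $Q_1^+$ with a pressure $\pi\in L^2$. It satisfies $w_2=w_3=0$ on $\{x_3=0\}$. Also $\varepsilon^{-1}1_F(\nabla u-A)\rightharpoonup1_{\{x_3>0\}}\nabla w$ in $L^2(Q_1)$.

*Step 3: the linearized problem.* Let $\xi=\zeta e_3$ with $\zeta\in C_c^\infty(Q_1)$, and let $\Phi_t=\mathrm{id}+t\xi$. The fields $(\operatorname{cof}D\Phi_t)^T\,u\circ\Phi_t$ are divergence free, and their zero sets change volume by $O(t)$. By (2), the derivative of $J$ at $t=0$ vanishes. By (5), this says
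$$\int_F\Big(2(\nabla u-A):\big[\nabla u\,D\xi+\nabla\big(u\operatorname{div}\xi-D\xi\,u\big)\big]-|\nabla u-A|^2\operatorname{div}\xi\Big)=0.$$
Divide by $\varepsilon$ and pass to the limit. We get
$$\int_{Q_1^+}\nabla w:\nabla\varphi=0,\qquad\varphi=\big(\partial_3(x_3\zeta),\,0,\,-\partial_1(x_3\zeta)\big).$$
This $\varphi$ is divergence free and has trace $\zeta e_1$. Combining this with the interior equation, we find
$$\int_{Q_1^+}(\nabla w:\nabla\varphi-\pi\operatorname{div}\varphi)=0$$
for all $H^1$ fields $\varphi$ with compact support in $Q_1$ and $\varphi_2=\varphi_3=0$ on $\{x_3=0\}$.

Test with $\partial_{-h}(\zeta^2\partial_hw)$, where $\partial_h$ is a tangential difference quotient. The pressure term is at most $C\|\pi\|_2(\|\zeta\nabla\partial_hw\|_2+\|\nabla w\|_2)$. So the tangential derivatives of $w$ are locally in $H^1$ up to the flat boundary. By Nečas's inequality, those of $\pi$ are locally in $L^2$. They solve the same problem, so the argument iterates. The normal derivatives are recovered from
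$$\partial_3w_3=-\operatorname{div}'w',\qquad\partial_3^2w'=\nabla'\pi-\Delta'w',\qquad\partial_3\pi=\Delta w_3.$$
Hence $\|w\|_{C^2(Q_{1/2}^+)}\le C$, and $\partial_3w_1=0$ on $\{x_3=0\}$.

It follows that $\nabla w(0)=\dot\tau\otimes e_3+e_1\otimes\dot\nu$, with $\dot\tau_1=\dot\nu_3=0$ and $\dot\tau_3+\dot\nu_1=0$. These conditions say that $(\dot\tau,\dot\nu)$ is tangent to the manifold of frames. So there is a frame within $C\varepsilon$ of $(e_1,e_3)$ whose matrix is $A+\varepsilon\nabla w(0)+O(\varepsilon^2)$.

Repeat Steps 2 and 3 in this new frame, with the same $\varepsilon$. The new limit has gradient $\nabla w-\nabla w(0)$. We may therefore assume that $|\nabla w(x)|\le C|x|$ on $Q^+_{1/2}$.

*Step 4: comparison.* Let $\mu$ be a weak limit of the measures $|\nabla W|^2dx$. Fix a small $\vartheta$, and choose $t\in(2\vartheta,3\vartheta)$ with $\mu(\partial Q_t)=0$. For $t'<t$, take $\zeta\in C_c^\infty(Q_t;[0,1])$ equal to $1$ on $Q_{t'}$. Put
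$$\widetilde W=\zeta w+(1-\zeta)W,\qquad\gamma=(1-\zeta)g+\zeta\big(b-\varepsilon w_1(x',0)\big),\qquad\Phi(x)=(x',x_3+\gamma(x)).$$
Since $\partial_3\gamma\to0$ and $|\nabla'\gamma|\le1+o(1)$ uniformly, $\Phi$ is eventually bi-Lipschitz with an absolute constant. Define
$$\tilde u\circ\Phi=(x_3+\gamma-b)e_1+\varepsilon\widetilde W\quad\text{on }Q_t^+,$$
and set $\tilde u=0$ on the rest of $\Phi(Q_t)$. The right-hand side vanishes on $\{x_3=0\}$, so $\tilde u\in H^1$. Also $\tilde u=u$ near $\partial\Phi(Q_t)$, and
$$\int_{\Phi(Q_t^+)}|\nabla\tilde u-A|^2\le C\varepsilon^2\int_{Q_t^+}|\nabla\widetilde W|^2.$$
Since $\operatorname{tr}A=0$, the same bound holds for $\int|\operatorname{div}\tilde u|^2$. The divergence has mean zero, and the domains $\Phi(Q_t^+)$ are uniformly John. So Bogovskii's lemma in $\Phi(Q_t^+)$ makes $\tilde u$ divergence free and preserves the bound.

Now apply (3) and (5). The rescaled error in (3) is $O(r^3)=O(\varepsilon^6)$. Since $W\to w$ in $L^2$,
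$$\limsup\ \varepsilon^{-2}\int_{F\cap B_\vartheta}|\nabla u-A|^2\le C\int_{Q_t^+}|\nabla w|^2+C\mu(\overline{Q_t}\setminus Q_{t'}).$$
As $t'\to t$, the right side tends to a limit at most $C\vartheta^5$. The new squared excess at radius $\vartheta r/20$ is therefore at most $(C\vartheta^2+\vartheta+o(1))\varepsilon^2$. Fix $\vartheta$ small and put $s=\vartheta/20$. Admissibility follows from Step 1. ∎

**Proposition 10.** *There is $\alpha>0$ with the following property. Suppose that a half-space solution is a blow-up along $(y_k,r_k)$. Then, for large $k$, the set $\partial K\cap B_{r_k}(y_k)$ is nonempty. Near each of its points, $F$ is a $C^{1,\alpha}$ epigraph, $u\in C^{1,\alpha}(\overline F)$, and $|\omega|=1$ on $\partial K$.*

*Proof.* The rescaled boundaries converge locally to the plane $\nu^\perp$. So the frame $(\tau,\nu)$ is admissible at $(y,r_k)$, with excess $o(1)$, uniformly for $y\in\partial K\cap B_{2r_k}(y_k)$. Iterate Lemma 9 at each such $y$. The frames stay within $o(1)$ of $(\tau,\nu)$ and converge to a frame with matrix $A_y$. With $s^\alpha=\frac12$,
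$$\rho^{-3}\int_{F\cap B_\rho(y)}|\nabla u-A_y|^2\le o(1)\,(\rho/r_k)^{2\alpha}\qquad(\rho\le r_k).\tag{10}$$

Step 1 of Lemma 9 applies uniformly at all these centres and scales. So, for large $k$ and $\rho\le r_k/4$, the part of $B_\rho(y)$ where $(x-y)\cdot\nu>\rho/10$ lies in $F$. The part where $(x-y)\cdot\nu<-\rho/10$ lies in $K$. Hence $F$ is locally a Lipschitz epigraph.

By (10), interior estimates and Campanato's theorem, $\nabla u$ is $C^\alpha$ up to the boundary, and $\nabla u(y)=A_y$. In particular $|\omega(y)|=1$. Finally, $u\cdot\tau$ vanishes on the graph and has derivative close to $1$ in the direction $\nu$. Apply the implicit function theorem to a $C^{1,\alpha}$ extension of it from $\overline F$. This shows that the graph is $C^{1,\alpha}$. ∎

Let $\mathrm{Reg}$ be the set of boundary points near which these conclusions hold. It is relatively open.

## 7. The sharp vorticity bound

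Call $x_0\in\partial K$ a *contact point* if it lies on the boundary of a ball $B_*\subset K$. Contact points are dense in $\partial K$, because $K$ is the closure of its interior.

**Proposition 11.** *We have $|\omega|<1$ in $F$. If $x_0$ is a contact point and $\limsup_{F\ni x\to x_0}|\omega(x)|=1$, then $x_0\in\overline{\mathrm{Reg}}$.*

*Proof. Step 1: the competitor.* Fix $x\in F$ and a unit vector $a$ with $a\cdot\omega(x)=|\omega(x)|$. Let $\phi$ be the uniform probability density on $B_{d(x)/2}(x)$. For small $\epsilon>0$, let $q$ minimize
$$\int\Big(\tfrac12|\nabla q|^2+(1_K-\epsilon\phi)q\Big)$$
among $q\ge0$ with $q\in L^6$ and $\nabla q\in L^2$. By the theory of the obstacle problem, $q\in W^{2,m}_{\rm loc}$ for all $m<\infty$, and
$$\Delta q=1_S-\epsilon\phi,\qquad S=K\cap\{q>0\}.$$
Thus $q$ is a Newtonian potential. Since $q\ge0$, we have $|S|\le\epsilon$. Also $\sup q=O(\epsilon)$. In this proof, $O(\cdot)$ refers to $\epsilon\to0$ with $x$ fixed.

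The field $z=a\times\nabla q$ lies in $\mathcal V$ and vanishes on $K\setminus S$. Its curl is $a\Delta q-\nabla\partial_aq$. The vorticity $\omega$ is divergence free, zero a.e. on $K$, and harmonic in $F$. Therefore
$$\int\nabla u:\nabla z=\int(a\cdot\omega)\Delta q=-\epsilon|\omega(x)|,\qquad\int|\nabla z|^2=|S|+O(\epsilon^2)-\int|\nabla\partial_aq|^2.$$
Let $B_i$ be finitely many disjoint balls in $\{q>0\}$. Replace $u+z$ in each $B_i$ by the Stokes solution $h_i$ with the same boundary values. The resulting field still vanishes on $K\setminus S$. So (2) yields
$$\sum_i\int_{B_i}|\nabla(u+z-h_i)|^2+\int|\nabla\partial_aq|^2\le2\epsilon\big(1-|\omega(x)|\big)+O(\epsilon^2).\tag{11}$$
Hence $|\omega(x)|\le1$. The inequality is strict by the maximum principle, since $F$ is connected and $\omega\in L^2$.

*Step 2: localization.* Fix $\rho>0$. We claim that $|S\cap B_\rho(x_0)|\ge\epsilon/2$ if $x$ is close to $x_0$ and $\epsilon$ is then small.

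Comparison with $0$ shows that $\nabla q/\epsilon$ is bounded in $L^2$. Any weak limit $G$ of $q/\epsilon$ vanishes a.e. on $K$ and satisfies $-\Delta G\le\phi$. So $G$ is at most the Green potential of $\phi$ in $\mathbb R^3\setminus\overline{B_*}$. That potential tends to zero in $L^1_{\rm loc}$ as $x\to x_0$.

Take $\zeta\in C_c^\infty(B_\rho(x_0);[0,1])$ equal to $1$ near $x_0$. The claim follows from the identity $\epsilon^{-1}\int_S\zeta=1+\epsilon^{-1}\int q\,\Delta\zeta$.

*Step 3: balls half filled by $K$.* For small $\epsilon$ we have $|\Delta q|\le1$. Harnack's inequality and the gradient estimate give $c>0$ such that, whenever $q(y)>0$,
$$q(y)/2\le q\le2q(y)\quad\text{on }B^y:=B_{c\sqrt{q(y)}}(y).$$
For small $\epsilon$, those $B^y$ that meet $K$ avoid $\operatorname{supp}\phi$. If $K$ fills more than half of $B^y$, the mean value formula and $\Delta q=1_K$ give $y'\in\partial B^y$ with $q(y')\ge(1+c')q(y)$.

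Start from $y\in S\cap\operatorname{int}K$, and iterate until $K$ fills at most half of the current ball. The process stops because $q$ is bounded. If it stops at once, shrink $B^y$ concentrically. Otherwise, move the centre along the last segment. In both cases continuity gives a ball $B\subset\{q>0\}$ that is exactly half filled by $K$. Since the radii grow geometrically, $y\in CB$.

By Vitali's lemma and Step 2, there are finitely many disjoint such balls $B_i\subset B_{2\rho}(x_0)$, of radius $O(\sqrt\epsilon)$, with $\sum|B_i|\ge c\epsilon$. On them, $\operatorname{curl}(u+z)=\omega+a1_K-\nabla\partial_aq$. By (11), one of these balls $B$ carries a harmonic field $H$ with
$$\frac1{|B|}\int_B|\omega+a1_K-H|^2\le C\big(1-|\omega(x)|\big)+O(\epsilon).$$

*Step 4: the limit.* Let $x\to x_0$ with $|\omega(x)|\to1$, taking $\epsilon$ sufficiently small for each $x$. We may assume that $a$ converges. Blow up along the balls $B$. The limit $U$ vanishes on exactly half of $B_1$, and $\operatorname{curl}U+a1_{\{U=0\}}$ is harmonic in $B_1$.

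This harmonic field equals $a$ on a set of positive measure, hence everywhere. So $\operatorname{curl}U=a$ on $\Omega\cap B_1$. By Lemma 7 and Proposition 10, $\mathrm{Reg}$ meets $B_{3\rho}(x_0)$. Since $\rho$ was arbitrary, $x_0\in\overline{\mathrm{Reg}}$. ∎

## 8. The bound is approached at every contact point

The difficulty in the next proof is that $K$ may disappear in a blow-up, since we have no lower bound for its density.

**Proposition 12.** *At every contact point $x_0$, the number $L=\limsup_{F\ni x\to x_0}|\omega(x)|$ equals $1$.*

*Proof.* If $L=0$, a blow-up centred at $x_0$ is harmonic in $\mathbb R^3$ and vanishes on a half-space. This contradicts non-degeneracy. Suppose then that $0<L<1$. We use the following fact.

> $(*)$ Let $U$ be a blow-up with centres in $K$ tending to $x_0$. Suppose that $a\cdot\operatorname{curl}U=L$ on a set of positive measure, where $|a|=1$. Then $U$ is linear of rank at least $2$, and $\operatorname{curl}U=La$.

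Indeed, $|\operatorname{curl}U|\le L$, so by the maximum principle $\operatorname{curl}U=La$ on a component $O$ of $\Omega$. By Lemma 7, $O$ has full measure. Thus $U$ is harmonic and Lipschitz, hence linear. Rank at most $1$ is impossible, since $\Omega$ would then have no component of full measure.

We also use the following consequence of (4) and the mean value property of $\operatorname{curl}h$. With bars denoting averages over balls,
$$|\bar\omega(y,r')-\bar\omega(y,r)|\le C\,\theta(y,r)^{1/2}\qquad(r/20\le r'\le r).\tag{12}$$

*Step 1: a doubling ball.* Take $x_k\to x_0$ in $F$ with $\omega(x_k)\to La$, where $|a|=1$. Blow up at nearest points $y_k\in K$, with $r_k=d(x_k)$. The convergence is smooth in the rescaled balls $B_{r_k}(x_k)$, and $a\cdot\operatorname{curl}U$ attains its maximum $L$ at the centre of the limit ball. So $(*)$ applies. For interior points $z_k$ of $K$ in $B_{r_k}(y_k)$, it gives $\theta(z_k,r_k)\to0$ and $\bar\omega(z_k,r_k)\to La$.

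Let $\rho_k$ be the first of the radii $20^{-j}r_k$, $j\ge0$, with $\theta(z_k,\rho_k/20)\ge\frac12\theta(z_k,\rho_k)$. It exists because $z_k$ is an interior point. Before this radius the densities decay geometrically. So (12) gives $\bar\omega(z_k,\rho_k)\to La$.

Rescale $B_{\rho_k}(z_k)$ to $B_2$ and drop the index. Then $0\in K$, and
$$0<\mu:=|K\cap B_2|\to0,\qquad|K\cap B_{1/10}|\ge c\mu.$$
For suitable positive numbers $\epsilon\to0$, the function $\sigma=L+2\epsilon-a\cdot\omega$ satisfies $\sigma\ge\epsilon$ in $B_2$ and $\bar\sigma(0,2)\le3\epsilon$.

*Step 2: an extremal ball.* Let $m(y,r)$ be a median of $\sigma$ on $B_r(y)$. Then $\epsilon\le m\le2\bar\sigma$. Put $D(y)=1-|y|$ and
$$\Psi(y,r)=\frac{D(y)^4\,r^{1/5}\,\theta(y,r)}{m(y,r)^2},\qquad y\in K\cap B_1,\quad0<r\le D(y)/10.$$
Choose $(y,r)$ with $\Psi(y,r)\ge\frac12\sup\Psi$. We have $\Psi(0,\frac1{10})\ge c\mu/\epsilon^2$ and $\Psi\le D^4/\epsilon^2$. Hence $D(y)^4\ge c\mu$.

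By (4), $\sigma$ is within $C\sqrt\mu$ in $L^2(B_2)$ of a harmonic function. That function tends to zero in $L^1(B_2)$, and so uniformly in $B_1$. For $D(y)/20\le R\le D(y)/10$ we conclude that
$$\bar\sigma(y,R)\le o(1)+C\big(\mu/D(y)^3\big)^{1/2}\to0.\tag{13}$$

We claim that $m(y,r)\to0$. Otherwise $m(y,r)\ge c$ along a subsequence. The choice of $(y,r)$ then gives
$$\theta(y,R)\le C(r/R)^{1/5}\,\bar\sigma(y,R)^2\qquad(r\le R\le D(y)/10).$$
By (12),
$$\bar\sigma(y,R/2)\le\big(1+C(r/R)^{1/10}\big)\,\bar\sigma(y,R).$$
The product of these factors over $R=2^jr$ is bounded. So (13) gives $\bar\sigma(y,r)\to0$, a contradiction.

*Step 3: a better ball.* Rescale $B_r(y)$ to $B_1$. Since $m(0,1)\to0$, the blow-up has $a\cdot\operatorname{curl}U=L$ on at least half of $B_1$. By $(*)$, its zero set lies in a line $\Gamma$.

On compact subsets of $B_5\setminus\Gamma$, the functions $\sigma/m(0,1)$ are eventually positive and harmonic. They are at most $1$ on half of $B_1$. By Harnack's inequality, they converge locally uniformly in $B_5\setminus\Gamma$ to a harmonic function $Y\ge0$. A line is polar in $\mathbb R^3$, so $Y$ extends to a superharmonic function in $B_5$. In particular $Y\in L^{5/2}(B_2)$.

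Fix a small $t>0$, and take a maximal $t$-separated set $\{y_i\}$ in $K\cap B_1$. We may assume that these points converge to points of $\Gamma$. By covering and the choice of the extremal ball,
$$0<\theta(0,1)\le\sum_it^3\theta(y_i,t)\le Ct^{-1/5}\,\theta(0,1)\sum_it^3\frac{m(y_i,t)^2}{m(0,1)^2}.$$
We have $\sigma\ge m(y_i,t)$ on half of $B_t(y_i)$. This includes a quarter of that ball lying at distance at least $ct$ from $\Gamma$, where the convergence is uniform. The balls have bounded overlap. Dividing by $\theta(0,1)$, passing to the limit and using Hölder's inequality, we get
$$1\le Ct^{-1/5}\int_{B_2\cap\{\operatorname{dist}(\cdot,\Gamma)<2t\}}Y^2\le C\,\|Y\|_{L^{5/2}(B_2)}^2\,t^{1/5}.$$
This is false for small $t$. ∎

**End of the proof of Theorem 2.** Parts (a) and (b) were proved in §4. By Propositions 11 and 12, $\overline{\mathrm{Reg}}$ contains all contact points. So $\mathrm{Reg}$ is dense in $\partial K$. Part (d) follows from Propositions 10 and 11 after undoing the dilation.

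Finally, let $K$ have a measure-theoretic normal at $y$. A blow-up $U$ centred at $y$ vanishes on a half-space. By (4), it solves the Stokes system in the complementary half-space. Boundary estimates give $|\nabla^2U|\le C/R$ on half-balls of radius $R$, so $U$ is linear there. Its vorticity has length at least $1$ by Lemma 7, and at most $1$ by Proposition 11. Thus $U$ is a half-space solution, and $y\in\mathrm{Reg}$ by Proposition 10. ∎

**Remark.** The flow equals $e$ at every point of $K$, and the interior of $K$ can be exhausted by smooth bodies whose volumes tend to $|K|$. Hence $\mathcal D_*$ is also the infimum over smooth bodies. It is also the minimum over compact bodies with the no-slip condition imposed quasi-everywhere. In particular, Theorem 2 applies to the three-dimensional minimizers considered in [DHN].
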